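\documentclass{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\title{An asymptotic formula for sums of transcendental dilates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every transcendental $\lambda\in\RR$, the minimum of $|A+\lambda\cdot A|$ over all sets $A$ of $n$ real numbers is $(1+o(1))e^{\sqrt{2\log n}}n$, and we find the leading term of the $o(1)$. This minimum was previously known only up to a constant factor in the exponent, by work of Konyagin and \L aba and of Conlon and Lim. The method also proves a conjecture of Bloom.
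\end{abstract}

\section{Introduction}

Given a real number $\lambda$ and a positive integer $n$, write
\[f_\lambda(n)=\min\{|A+\lambda\cdot A| : A\subset\RR,\ |A|=n\},\]
where $A+\lambda\cdot A=\{a+\lambda a':a,a'\in A\}$. This paper is about the asymptotic behaviour of $f_\lambda(n)$.

For algebraic $\lambda$, this behaviour is now understood. Bukh~\cite{B08} proved that $f_{p/q}(n)=(|p|+|q|+o(1))n$ for coprime integers $p$ and $q$, and Balog and Shakan~\cite{BS14} showed that the error here is bounded. Krachun and Petrov~\cite{KP20} conjectured that $f_\lambda(n)/n$ tends to an explicit limit for every algebraic $\lambda$. After several special cases had been settled~\cite{CLlin,KP20,KP23}, their conjecture was proved by Conlon and Lim~\cite{CLalg}.

All transcendental $\lambda$ give the same function, which we denote by $f(n)$. Konyagin and \L aba~\cite{KL06} discovered that it is superlinear, and stronger lower bounds were derived from Freiman-type theorems by Sanders~\cite{S08,S12} and Schoen~\cite{Sch11}. To our knowledge, the best estimates to date are
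\[e^{c\sqrt{\log n}}n\leq f(n)\leq e^{c'\sqrt{\log n}}n.\]
The lower bound is the main theorem of Conlon and Lim~\cite{CL}, whose proof takes $c=0.1$ for large $n$. The upper bound comes from an example in~\cite{KL06}, credited to Green (see~\cite{Bl25}), which gives $c'=2\sqrt{\log 2}+o(1)\approx 1.665$. We show that the correct constant is $\sqrt2$. In fact, we determine $f(n)$ itself asymptotically, together with a second-order term. All logarithms are natural.

\begin{thm}\label{thm:mainintro}
For every transcendental $\lambda\in\RR$ and every $n\geq 3$,
\[\min_{A\subset\RR,\ |A|=n}|A+\lambda\cdot A|=n\exp\left(\sqrt{2\log n}-\frac{\log\log n+O(1)}{12\sqrt{2\log n}}\right),\]
where the implied constant is absolute. In particular, $f(n)=(1+o(1))e^{\sqrt{2\log n}}n$.
\end{thm}

Bloom~\cite[Conjecture~1]{Bl25} proposed a different strengthening of the Conlon--Lim theorem, in which the size of $A+A$ is also taken into account. It follows quickly from our first four lemmas.

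\begin{thm}\label{thm:bloom}
Let $\lambda\in\RR$ be transcendental and let $K_1,K_2\geq 2$. If a finite non-empty set $A\subset\RR$ satisfies $|A+A|\leq K_1|A|$ and $|A+\lambda\cdot A|\leq K_2|A|$, then
\[\log|A|\leq 22(\log K_1)(\log K_2).\]
\end{thm}

To see where the formula in Theorem~\ref{thm:mainintro} comes from, consider a box
\[A=\left\{\sum_{i=1}^d a_i\lambda^i : a_i\in\ZZ,\ 0\leq a_i<n_i\right\}.\]
Then $A+\lambda\cdot A$ lies in a box with sides $n_1,n_1+n_2,\dots,n_{d-1}+n_d,n_d$. The example in~\cite{KL06} has all the $n_i$ equal, but it is better to take them proportional to a row of Pascal's triangle. If $n_i=t\binom{d-1}{i-1}$, then the larger box has sides $t\binom{d}{j}$ and its size turns out to be $|A|^{1+1/d}e^{d/2+o(1)}$. Choosing $d$ close to $\sqrt{2\log|A|}$ gives the main term. We carry out this calculation at the end of Section~\ref{sec:proof}.

Most of our work goes into the lower bound. As in~\cite{CL}, we first compress $A$. We then prove a sharp inequality for pieces of $A$ whose non-zero coordinates form a fixed interval. An inductive argument shows that almost all of an extremal set is covered by translates of very large pieces of this kind, and their contributions to $A+\lambda\cdot A$ can be made disjoint.

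\section{Proof of Theorem~\ref{thm:mainintro}}\label{sec:proof}

Let $V$ be the group of integer sequences $x=(x_i)_{i\in\ZZ}$ whose support $\supp x=\{i:x_i\neq0\}$ is finite, and let $\Phi:V\to V$ be the shift $\Phi(x)_i=x_{i-1}$. For transcendental $\lambda$, the map $x\mapsto\sum_i x_i\lambda^i$ embeds $V$ in $\RR$ and turns $\Phi$ into multiplication by $\lambda$. Write $V_+$ for the set of non-negative sequences in $V$, ordered coordinatewise. A finite set $A\subset V_+$ is \emph{compressed} if $x\in A$ whenever $x\in V_+$ and $x\leq y$ for some $y\in A$. If $A$ is compressed, then so is $A+\Phi(A)$. Intervals of indices are always non-empty intervals of integers.

Our starting point combines reductions due to Krachun and Petrov~\cite{KP20} and Conlon and Lim~\cite{CL}. We recall the argument, since for Theorem~\ref{thm:bloom} we also need to keep track of $A+A$.

\begin{lem}\label{lem:reduce}
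Let $\lambda$ be transcendental. For every finite $A\subset\RR$, there is a compressed $A'\subset V_+$ with $|A'|=|A|$, $|A'+A'|\leq|A+A|$ and $|A'+\Phi(A')|\leq|A+\lambda\cdot A|$.
\end{lem}

\begin{proof}
As the field $\QQ(\lambda)$ is infinite, some $\QQ(\lambda)$-linear functional on the span of $A$ is injective on $A$. Applying it, clearing denominators and translating increases neither sumset. We may therefore assume that $A\subset V_+$ and that all its elements are supported in $[1,N]$ for some $N$.

For finite $X\subset V_+$, form $C_k(X)$ as follows: on each line in the $k$-th coordinate direction, if $X$ has $r$ points, replace them by the points with $k$-th coordinates $0,\dots,r-1$. Since $|U+U'|\geq|U|+|U'|-1$ for finite non-empty $U,U'\subset\ZZ$, comparing the two sumsets line by line gives $|C_k(X)+C_k(Y)|\leq|X+Y|$. If $X$ is fixed by $C_j$, then so is $C_k(X)$. Hence $A'=C_1\cdots C_N(A)$ is compressed. Finally, $\Phi C_k=C_{k+1}\Phi$, while $C_{N+1}$ fixes $A$ and $C_1$ fixes $\Phi(A')$. Thus $C_1\cdots C_{N+1}$ sends $A$ to $A'$ and $\Phi(A)$ to $\Phi(A')$, which gives both inequalities.
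\end{proof}

It follows that $f(n)$ is the minimum of $|A+\Phi(A)|$ over all $n$-element sets $A\subset V$, and that the minimum is attained by a compressed set.

Let $h(p)=-p\log p-(1-p)\log(1-p)$, with $h(0)=h(1)=0$. For integers $d\geq1$ and reals $x\geq0$, put
\[\gamma(d)=\sum_{j=0}^d h(j/d)\qquad\text{and}\qquad\psi(x)=\min_{d\geq1}\left(\frac xd+\gamma(d)\right).\]
We will prove Theorem~\ref{thm:mainintro} in the following form. The two statements are equivalent by Lemma~\ref{lem:psi} below.

\begin{thm}\label{thm:main}
For $n\geq3$ and $L=\log n$, we have $f(n)=n\exp\big(\psi(L)+O(L^{-1/2})\big)$.
\end{thm}

We need the Pl\"unnecke--Ruzsa inequality (see~\cite{P12}) in the following form: if $X$ and $A$ are finite non-empty subsets of an abelian group with $|X+A|\leq K|X|$, then $|A+A+A|\leq K^3|X|$. The next lemma is a version of the known fact that a set of small doubling meets few residue classes modulo $2$ (see Manners~\cite[Appendix~B]{M15} and Green, Manners and Tao~\cite{GMT}).

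\begin{lem}\label{lem:supports}
Let $A$ be non-empty and compressed, and suppose that $|A+A|\leq K|A|$ or $|A+\Phi(A)|\leq K|A|$. Then the elements of $A$ have at most $K^3$ different supports, each of size at most $3\log_2K$.
\end{lem}

\begin{proof}
Let $U$ be the set of $\{0,1\}$-valued sequences in $A$. Since $A$ is compressed, $|U|$ is the number of supports, and $|U|\geq2^{|S|}$ for each support $S$. The sums $2x+u$ with $x\in A$ and $u\in U$ are all distinct, so $|A||U|\leq|A+A+A|\leq K^3|A|$.
\end{proof}

Call a finite non-empty set $P\subset V_+$ \emph{pure} if all its elements have the same support, denoted by $\supp P$. We attach side lengths to such a set, in the spirit of the box theorem of Bollob\'as and Thomason~\cite{BT95}. Let $X$ be a uniformly random element of $P$, write $H$ for Shannon entropy and set
\[\ell_i(P)=\begin{cases}\exp H(X_i\mid X_j:j<i)&\text{if }i\in\supp P,\\0&\text{otherwise.}\end{cases}\]
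Then $\ell_i(P)\geq1$ on $\supp P$ and $\ell_i(\Phi(P))=\ell_{i-1}(P)$. By the chain rule,
\[\prod_{i\in\supp P}\ell_i(P)=|P|.\]
For $Z\subset V_+$ and finite $T\subset\ZZ$, let $[Z]_T$ be the set of $x\in V_+$ such that $\supp x=T$ and $x\leq z$ for some $z\in Z$. The following lemma says that pure sets grow under addition at least as fast as the corresponding boxes. Its proof uses the triangular map from Knothe's proof of the Brunn--Minkowski inequality~\cite{K57}.

\begin{lem}\label{lem:box}
If $P$ and $Q$ are pure and $T\subset\ZZ$ is finite, then
\[|[P+Q]_T|\geq\prod_{i\in T}\big(\ell_i(P)+\ell_i(Q)\big).\]
\end{lem}

\begin{proof}
We may assume that $\emptyset\neq T\subseteq\supp P\cup\supp Q$, as the claim is trivial otherwise. Let $X$ be uniform on $P$. For $u\in(0,1]^T$, we define integers $x_i=x_i(u)$ for $i\in T$ in increasing order of $i$. Writing $\PP_i$ for probability conditioned on $X_j=x_j$ for all $j\in T$ with $j<i$, we let $x_i$ be the unique integer with
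\[\PP_i(X_i<x_i)<u_i\leq\PP_i(X_i\leq x_i).\]
Then $x(u)$ is always the restriction to $T$ of an element of $P$, and for uniformly random $u$ it has the same distribution as $(X_i)_{i\in T}$. For $i\in T\cap\supp P$, put
\[\sigma_i(u)=\frac1{\PP_i(X_i=x_i)}\qquad\text{and}\qquad\xi_i(u)=x_i-1+\sigma_i(u)\big(u_i-\PP_i(X_i<x_i)\big).\]
Note that $\xi_i(u)\in(x_i-1,x_i]\subseteq(0,x_i]$. Moreover, $\xi_i$ depends only on the $u_j$ with $j\leq i$ and is strictly increasing in $u_i$. Since conditioning does not increase entropy,
\begin{equation}\label{eq:ent}
\int\log\sigma_i(u)\,du=H(X_i\mid X_j:j\in T,\ j<i)\geq\log\ell_i(P).
\end{equation}
For $i\in T\setminus\supp P$, put $\sigma_i=\xi_i=0$. Define $x'$, $\sigma'$ and $\xi'$ from $Q$ in the same way, and let $\zeta=\xi+\xi'$.

The map $\zeta:(0,1]^T\to\RR^T$ is injective, as one sees from the first coordinate in which two inputs differ. Its domain splits into finitely many boxes on which $x$ and $x'$ are constant, and on each of them $\zeta$ is affine, with diagonal linear part $(\sigma_i+\sigma_i')_{i\in T}$. Also $0<\zeta_i\leq x_i+x_i'$ for all $i\in T$, so rounding up the coordinates of $\zeta(u)$ gives an element of $[P+Q]_T$. The image of $\zeta$ therefore has volume at most $|[P+Q]_T|$, and Jensen's inequality gives
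\[\log|[P+Q]_T|\geq\log\int\prod_{i\in T}(\sigma_i+\sigma'_i)\,du\geq\sum_{i\in T}\int\log(\sigma_i+\sigma_i')\,du.\]
The $i$-th summand is at least $\log(\ell_i(P)+\ell_i(Q))$. If $i$ lies in just one of the two supports, this is~\eqref{eq:ent}. If it lies in both, it follows from~\eqref{eq:ent} and Jensen's inequality for the increasing convex function $(s,s')\mapsto\log(e^s+e^{s'})$.
\end{proof}

\begin{lem}\label{lem:product}
If $A$ is compressed and $P,Q\subseteq A$ are pure, then
\begin{equation}\label{eq:product}
|A+\Phi(A)|\geq\prod_{i\in\ZZ}\big(1+\ell_i(P)+\ell_{i-1}(Q)\big).
\end{equation}
In particular, $\ell_k(P)\leq|A+\Phi(A)|/|P|$ for every $k$.
\end{lem}

\begin{proof}
The sets $[P+\Phi(Q)]_T$ are disjoint subsets of $A+\Phi(A)$, so~\eqref{eq:product} follows by summing Lemma~\ref{lem:box} over $T$. When $Q=P$, the product is at least
\[\prod_{i\leq k}(1+\ell_i(P))\prod_{i>k}(1+\ell_{i-1}(P))=(1+\ell_k(P))\prod_{i\in\ZZ}(1+\ell_i(P))\geq\ell_k(P)|P|.\qedhere\]
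\end{proof}

We next collect the properties of $\gamma$ and $\psi$ that we will use.

\begin{lem}\label{lem:psi}
We have $\gamma(d)\leq d/2$ for all $d$. The function $\psi$ is increasing, concave and $1$-Lipschitz, with $\psi(0)=0$. For $x\geq1$, both $\psi(x)$ and the value of $x/d+\gamma(d)$ at $d=\lfloor\sqrt{2x}\rfloor$ are
\[\sqrt{2x}-\frac{\log x+O(1)}{12\sqrt{2x}}.\]
\end{lem}

\begin{proof}
Since $h$ is concave, the trapezium rule gives $\gamma(d)/d\leq\int_0^1h=1/2$. The stated properties of $\psi$ hold because it is a minimum of affine functions with slopes in $(0,1]$ and $\gamma(d)\geq\gamma(1)=0$. The Euler--Maclaurin estimate $\sum_{j=1}^dj\log j=(\frac{d^2}2+\frac d2+\frac1{12})\log d-\frac{d^2}4+O(1)$ yields
\[\gamma(d)=(d+1)\log d-\frac2d\sum_{j=1}^dj\log j=\frac d2-\frac{\log d}{6d}+O(1/d).\]
With $r=\sqrt{2x}$, which we may assume to be large, we obtain
\[\frac xd+\gamma(d)=r+\frac{(d-r)^2}{2d}-\frac{\log d}{6d}+O(1/d).\]
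At $d=\lfloor r\rfloor$, this is $r-\frac{\log r}{6r}+O(1/r)$, which is the claimed expression. A minimising $d$ must therefore satisfy $(d-r)^2/d=O(1)$. Hence $d=r+O(\sqrt r)$ and $\frac{\log d}d=\frac{\log r}r+O(1/r)$, which gives the matching lower bound for $\psi(x)$.
\end{proof}

In particular, $\psi(x)=\sqrt{2x}+O(1)$ for all $x\geq0$. By concavity, we also have
\begin{equation}\label{eq:slope}
\psi(x-y)\geq(1-y/x)\psi(x)\geq\psi(x)-O(y/\sqrt x)\qquad\text{for }x\geq1\text{ and }0\leq y\leq x.
\end{equation}

The function $\gamma$ enters through the weighted AM--GM inequality
\begin{equation}\label{eq:amgm}
u+v\geq e^{h(p)}u^{1-p}v^p\qquad(u,v\geq0,\ 0\leq p\leq1),
\end{equation}
where $0^0=1$ and equality holds if $v=p(u+v)$. For an interval $I=[a+1,a+d]$, write $I^+=[a+1,a+d+1]$. If $P$ is pure and $I\subseteq\supp P$, define
\[\alpha_I(P)=\sum_{j=1}^d\frac{d+1-j}d\log\ell_{a+j}(P)\qquad\text{and}\qquad\beta_I(P)=\sum_{j=1}^d\frac jd\log\ell_{a+j}(P),\]
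so that
\begin{equation}\label{eq:ab}
\alpha_I(P)+\beta_I(P)=\left(1+\frac1d\right)\sum_{i\in I}\log\ell_i(P).
\end{equation}
A \emph{block} is a pure set whose support is an interval. For a block $P$ with support $I$, we abbreviate $\alpha_I(P)$ and $\beta_I(P)$ to $\alpha(P)$ and $\beta(P)$. Both lie between $0$ and $\log|P|$, and~\eqref{eq:ab} gives
\begin{equation}\label{eq:diag}
\alpha(P)+\beta(P)+\gamma(|I|)\geq\log|P|+\psi(\log|P|).
\end{equation}

\begin{lem}\label{lem:interval}
If $P$ and $Q$ are pure sets whose supports contain the interval $I$, then
\[\sum_{i\in I^+}\log\big(\ell_i(P)+\ell_{i-1}(Q)\big)\geq\alpha_I(P)+\beta_I(Q)+\gamma(|I|).\]
The same lower bound holds for $\log|[P+\Phi(Q)]_{I^+}|$.
\end{lem}

\begin{proof}
Let $I=[a+1,a+d]$. For $j=0,\dots,d$, apply~\eqref{eq:amgm} with $u=\ell_{a+j+1}(P)$, $v=\ell_{a+j}(Q)$ and $p=j/d$, and multiply the results. The second claim then follows from Lemma~\ref{lem:box}.
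\end{proof}

Taking $P=Q$ to be a block and using~\eqref{eq:diag}, we get a bound of exactly the strength we want. It remains to pass from blocks to general sets with almost no loss. From now on, $n$ is sufficiently large and $L=\log n$. We call a set $A$ \emph{efficient} if it is compressed, $|A|=n$ and $|A+\Phi(A)|\leq e^{\psi(L)}n$. We first show that any two very large blocks in an efficient set look alike.

\begin{lem}\label{lem:stable}
Let $A$ be efficient and $1\leq\Delta\leq\sqrt L$. Let $P,Q\subseteq A$ be blocks of size at least $e^{-\Delta}n$, with supports $I$ and $I'$. Then $I\cap I'\neq\emptyset$ and $|I\triangle I'|=O(\Delta)$. If $I=I'$, then also $|\alpha(P)-\alpha(Q)|\leq2\Delta$ and $|\beta(P)-\beta(Q)|\leq2\Delta$.
\end{lem}

\begin{proof}
If $I$ and $I'$ were disjoint, say with $I$ to the left of $I'$, then $P$ and $\Phi(Q)$ would have disjoint supports. This would give $|A+\Phi(A)|\geq|P||Q|\geq e^{-2\sqrt L}n^2$, which is impossible for large $n$. So $J=I\cap I'$ is an interval, say $J=[a+1,a+d]$. For $i\notin J$, let $\rho_i=\log(1+\ell_i(P)+\ell_i(Q))$, and put
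\[w=\frac12\sum_{i\in J}\log\big(\ell_i(P)\ell_i(Q)\big),\qquad R=\sum_{i\notin J}\rho_i,\qquad M=R-\rho_a-\rho_{a+d+1}.\]
Then $0\leq w\leq L$ and
\begin{equation}\label{eq:mass}
2w+R\geq\log|P|+\log|Q|\geq2L-2\Delta.
\end{equation}
By Lemma~\ref{lem:product}, all the side lengths of $P$ and $Q$ are at most $e^{\psi(L)+\Delta}$, so $R=M+O(\sqrt L)$.

Now apply~\eqref{eq:product} to both $(P,Q)$ and $(Q,P)$, take logarithms and add. By Lemma~\ref{lem:interval} and~\eqref{eq:ab}, the indices in $J^+$ contribute at least $2(1+1/d)w+2\gamma(d)\geq2w+2\psi(w)$. If $i\notin J^+$, then $i$ and $i-1$ lie outside $J$ and on the same side of it. At most one of $I$ and $I'$ extends beyond $J$ on that side, so $i$ contributes exactly $\rho_i+\rho_{i-1}$. These contributions sum to $R+M$. Using~\eqref{eq:mass}, we conclude that
\[2L+2\psi(L)\geq2w+2\psi(w)+R+M\geq2L-2\Delta+2\psi(w)+M.\]
Since~\eqref{eq:mass} also gives $L-w\leq M/2+O(\sqrt L)$, it follows from~\eqref{eq:slope} that
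\[M\leq2\Delta+2(\psi(L)-\psi(w))\leq2\Delta+O(1+M/\sqrt L).\]
Thus $M=O(\Delta)$. As $\rho_i\geq\log2$ for all $i\in I\triangle I'$, we get $|I\triangle I'|\leq2+M/\log2=O(\Delta)$.

Suppose finally that $I=I'$. By Lemma~\ref{lem:interval}, both $\alpha(P)+\beta(Q)+\gamma(d)$ and $\alpha(Q)+\beta(P)+\gamma(d)$ are at most $L+\psi(L)$. On the other hand,~\eqref{eq:diag} and the Lipschitz property of $\psi$ give $\alpha(Q)+\beta(Q)+\gamma(d)\geq L+\psi(L)-2\Delta$. Subtracting, we find that $\alpha(P)-\alpha(Q)\leq2\Delta$ and $\beta(P)-\beta(Q)\leq2\Delta$, and the claim follows by symmetry.
\end{proof}

We now cut an efficient set $A$ into translates of blocks. Given an interval $I=[a+1,a+d]$ and a sequence $z\in V_+$ that vanishes on $[a,a+d+1]$, let
\[P(I,z)=\{x\in V_+:\supp x=I,\ z+x\in A\}.\]
We call the pair $(I,z)$ a \emph{fibre} if $|P(I,z)|\geq\exp(L^{1/4})$. In this case $P=P(I,z)$ is a block contained in $A$, and we define the \emph{type} of the fibre to be the triple $(I,\lfloor\alpha(P)\rfloor,\lfloor\beta(P)\rfloor)$. For each type $\tau$ that occurs, let $A_\tau\subseteq A$ be the union of the sets $z+P(I,z)$ over all fibres of type $\tau$. This union is disjoint. Put
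\[s(\tau)=1+\log(n/|A_\tau|)\geq1,\]
and call $\tau$ \emph{popular} if $|A_\tau|\geq n/L^5$, that is, if $s(\tau)\leq1+5\log L$.

\begin{lem}\label{lem:cover}
If $A$ is efficient, then the sets $A_\tau$ with $\tau$ popular cover all but $O(n/L)$ elements of $A$.
\end{lem}

\begin{proof}
Let $K=e^{\psi(L)}$ and $k=3\log_2K=O(\sqrt L)$. By Lemma~\ref{lem:supports}, every support in $A$ has size at most $k$ and there is a pure $P_0\subseteq A$ with $|P_0|\geq n/K^3$. Let $W=\supp\Phi(P_0)$. If $x,y\in A$ differ somewhere outside $W$, then $x+\Phi(P_0)$ and $y+\Phi(P_0)$ are disjoint subsets of $A+\Phi(A)$. Hence the elements of $A$ have at most $K^4$ different restrictions to $\ZZ\setminus W$. The number of $x\in A$ with $x_i<\exp(L^{1/4})$ for all $i\in W$ is therefore at most
\[K^4\big(1+\exp(L^{1/4})\big)^k=\exp(O(L^{3/4}))\leq n/L.\]

Any other $x\in A$ has $x_i\geq\exp(L^{1/4})$ for some $i\in W$. Let $I$ be the maximal interval in $\supp x$ containing $i$, and obtain $z$ from $x$ by setting the coordinates in $I$ to zero. Then $x\in z+P(I,z)$. By lowering the $i$-th coordinate of $x$, we see that $|P(I,z)|\geq x_i$, so $(I,z)$ is a fibre. Since $I$ meets $W$ and has length at most $k$, at most $k^3(L+1)^2=O(L^{7/2})$ types arise in this way. Those that are not popular account for $O(nL^{-3/2})$ elements.
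\end{proof}

The next lemma is the heart of the argument. If a popular type had many fibres, then their base points $z$ would form a set with a large sum of dilates of its own, and this would make $A+\Phi(A)$ too big. To make this precise, define the deficit $\delta(m)$ for $m\geq1$ by
\[f(m)=m\exp\big(\psi(\log m)-\delta(m)\big).\]
For $D\geq0$, say that $n$ is \emph{$D$-critical} if $\delta(n)\geq0$ and $\delta(m)\leq\delta(n)+D$ for all $m\leq n$. For such an $n$, any compressed $n$-element set $A$ with $|A+\Phi(A)|=f(n)$ is efficient. In the next two lemmas and their proofs, $n$ is sufficiently large in terms of $D$ and implied constants may depend on $D$.

\begin{lem}\label{lem:large}
Let $n$ be $D$-critical and let $A$ be a compressed $n$-element set with $|A+\Phi(A)|=f(n)$. Then every fibre $(I,z)$ of a popular type $\tau$ satisfies $\log|P(I,z)|\geq L-O(s(\tau)^2)$.
\end{lem}

\begin{proof}
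Write $P=P(I,z)$, $v=\log|P|$, $\Delta=L-v$ and $s=s(\tau)$. Let $B$ be the set of all $y$ such that $(I,y)$ is a fibre of type $\tau$, and let $m=|B|\leq n$. By~\eqref{eq:ab}, we have $\log|P(I,y)|\leq v+2$ for each $y\in B$. Therefore
\begin{equation}\label{eq:m}
\log m\geq\log|A_\tau|-v-2=\Delta-s-1,\qquad\text{and so}\qquad\psi(\log m)\geq\psi(\Delta)-s-1.
\end{equation}

For each element of $B+\Phi(B)$, choose one representation $y+\Phi(y')$ with $y,y'\in B$ and consider the set
\[y+\Phi(y')+\big[P(I,y)+\Phi(P(I,y'))\big]_{I^+}.\]
These sets lie in $A+\Phi(A)$, since the latter is compressed. They are pairwise disjoint, since every $y+\Phi(y')$ vanishes on $I^+$. By Lemma~\ref{lem:interval} and~\eqref{eq:diag}, each has size at least
\[\exp\big(\alpha(P)+\beta(P)+\gamma(|I|)-2\big)\geq\exp(v+\psi(v)-2).\]
As $|B+\Phi(B)|\geq f(m)$, we obtain
\[L+\psi(L)-\delta(n)\geq\log m+\psi(\log m)-\delta(m)+v+\psi(v)-2.\]
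By~\eqref{eq:m} and the inequality $\delta(m)\leq\delta(n)+D$, this implies that
\[\psi(v)+\psi(\Delta)-\psi(v+\Delta)\leq2s+4+D.\]
Now $\psi(x)=\sqrt{2x}+O(1)$ and $\sqrt v+\sqrt\Delta-\sqrt{v+\Delta}\geq\frac12\sqrt{\min(v,\Delta)}$, so $\min(v,\Delta)=O(s^2)$. Since $s=O(\log L)$ and $v\geq L^{1/4}$, the minimum must be $\Delta$.
\end{proof}

We can now add up the contributions of the fibres.

\begin{lem}\label{lem:critical}
If $n$ is $D$-critical, then $\delta(n)=O(L^{-1/2})$.
\end{lem}

\begin{proof}
Let $A$ be a compressed $n$-element set with $|A+\Phi(A)|=f(n)$. For $1\leq t\leq2+5\log L$, consider the popular types with $s(\tau)\leq t$. By Lemma~\ref{lem:large}, we may apply Lemma~\ref{lem:stable} to the blocks of any two of their fibres, with a common value $\Delta=O(t^2)$. This leaves $O(t^2)$ choices for each endpoint of the interval and then, given the interval, $O(t^2)$ choices for each of the other two entries of the type. So there are $O(t^8)$ such types. Since $|A_\tau|=e^{1-s(\tau)}n$, grouping the types by $t=\lceil s(\tau)\rceil$ gives
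\begin{equation}\label{eq:moment}
\sum_{\tau\text{ popular}}|A_\tau|\,s(\tau)^2=O\Big(n\sum_{t\geq1}t^{10}e^{-t}\Big)=O(n).
\end{equation}
Lemma~\ref{lem:stable} also shows that the intervals of the popular types intersect pairwise, so they have a common point $i_0$.

Let $(I,z)$ be a fibre of a popular type $\tau$, with $I=[a+1,a+d]$ and $P=P(I,z)$. Write $z=z^-+z^+$, where $z^-$ is supported on indices at most $a-1$ and $z^+$ on indices at least $a+d+2$. Set
\[E(I,z)=z^-+\Phi(z^+)+[P+\Phi(P)]_{I^+}.\]
Both $z^-+P$ and $z^++P$ lie in $A$, so $E(I,z)$ lies in the compressed set $A+\Phi(A)$. Every element of $E(I,z)$ is positive on $I^+$ and zero at $a$ and $a+d+2$. Thus $I^+$ is the maximal interval in its support that contains $i_0$, and the remaining coordinates determine $z^-$ and $z^+$. It follows that the sets $E(I,z)$, taken over all fibres of popular types, are pairwise disjoint.

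By Lemma~\ref{lem:interval} and~\eqref{eq:diag}, followed by Lemma~\ref{lem:large} and~\eqref{eq:slope},
\[|E(I,z)|\geq|P|e^{\psi(\log|P|)}\geq|P|e^{\psi(L)}\big(1-O(s(\tau)^2/\sqrt L)\big).\]
Summing over the fibres and using Lemma~\ref{lem:cover} and~\eqref{eq:moment}, we find that
\[f(n)\geq e^{\psi(L)}\sum_{\tau\text{ popular}}|A_\tau|\big(1-O(s(\tau)^2/\sqrt L)\big)\geq e^{\psi(L)}n\big(1-O(L^{-1/2})\big).\qedhere\]
\end{proof}

All that is left is to remove the assumption of criticality and to analyse the construction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large. If $\delta$ were unbounded above, there would be arbitrarily large $n$ with $\delta(n)=\max_{m\leq n}\delta(m)\geq1$. These $n$ would be $0$-critical, contradicting Lemma~\ref{lem:critical}. Hence $D=\sup_m\delta(m)$ is a finite absolute constant, and $D\geq\delta(1)=0$. Every $n$ with $\delta(n)\geq0$ is $D$-critical, so a second application of Lemma~\ref{lem:critical} shows that $\delta(n)\leq O(L^{-1/2})$ for all large $n$. This is the lower bound on $f(n)$.

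For the upper bound, let $d=\lfloor\sqrt{2L}\rfloor$ and $b_i=t\binom{d-1}{i-1}$, where the real number $t>0$ is chosen so that $b_1\cdots b_d=n$. The standard estimate $\binom kj\leq e^{kh(j/k)}$ gives
\[\prod_{j=0}^{d-1}\binom{d-1}j\leq e^{(d-1)\gamma(d-1)}\leq e^{(d-1)^2/2}\leq n,\]
so $t\geq1$. With $b_0=b_{d+1}=0$, we have $b_j+b_{j+1}=t\binom dj$ and $b_j=\frac jd(b_j+b_{j+1})$ for $0\leq j\leq d$. The equality case of~\eqref{eq:amgm} therefore yields
\begin{equation}\label{eq:pascal}
t^{d+1}\prod_{j=0}^d\binom dj=\prod_{j=0}^de^{h(j/d)}b_{j+1}^{1-j/d}b_j^{j/d}=e^{\gamma(d)}n^{1+1/d}.
\end{equation}

We must round the $b_i$ to integers, taking some care over the two shortest sides. Put $n_1=n_d=\lceil t\rceil$, define $u>0$ by $\lceil t\rceil^2u^{d-2}=t^d$ and put $n_i=\lceil u\binom{d-1}{i-1}\rceil$ for $1<i<d$. Then $n_1\cdots n_d\geq n$, so we may choose a set $A$ of $n$ sequences supported in $[1,d]$ with $0\leq x_i<n_i$ for $1\leq i\leq d$. Since $t\leq\lceil t\rceil\leq2t$ and $d\geq4$, we have $t/2\leq u\leq t$. In particular, $\lceil t\rceil\leq4u$ and $1\leq2u$, so $n_i\leq u\big(\binom{d-1}{i-1}+3\big)$ for every $i$. Hence
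\[|A+\Phi(A)|\leq n_1n_d\prod_{j=1}^{d-1}(n_j+n_{j+1})\leq\lceil t\rceil^2u^{d-1}\prod_{j=1}^{d-1}\left(\binom dj+6\right)\leq e^{O(1/d)}t^{d+1}\prod_{j=0}^d\binom dj,\]
where the last step uses $\sum_{j=1}^{d-1}\binom dj^{-1}=O(1/d)$. By~\eqref{eq:pascal} and Lemma~\ref{lem:psi}, the right-hand side is $n\exp(\psi(L)+O(L^{-1/2}))$.
\end{proof}

\section{Proof of Theorem~\ref{thm:bloom}}

Here we need only Lemmas~\ref{lem:reduce}, \ref{lem:supports} and~\ref{lem:product}. The point is that $K_1$ controls the number of sides of a large pure subset, while $K_2$ controls their lengths.

\begin{proof}[Proof of Theorem~\ref{thm:bloom}]
By Lemma~\ref{lem:reduce}, we may assume that $A\subset V_+$ is compressed, with $|A+A|\leq K_1|A|$ and $|A+\Phi(A)|\leq K_2|A|$. Lemma~\ref{lem:supports}, applied with $K=\min(K_1,K_2)$, gives a pure set $P\subseteq A$ with $|P|\geq|A|/K^3$ and $|\supp P|\leq3\log_2K_1$. By Lemma~\ref{lem:product}, we have $\ell_i(P)\leq K_2K^3\leq K_2^4$ for every $i$. Since $K_2\geq2$, it follows that
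\[\log|A|\leq3\log K_1+\sum_{i\in\supp P}\log\ell_i(P)\leq3\log K_1+12(\log_2K_1)(\log K_2)\leq\frac{15}{\log2}(\log K_1)(\log K_2),\]
and $15/\log2<22$.
\end{proof}

We close by noting that neither the embedding of $V$ nor the proof of Lemma~\ref{lem:reduce} uses any special property of $\RR$. Both theorems therefore hold, with the same constants, in every field of characteristic zero and for every element $\lambda$ that is transcendental over $\QQ$.

\end{document}
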